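\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}^{n-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\llcorner}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\wsto}{\stackrel{*}{\rightharpoonup}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inc}{inc}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

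\title[Minimal Energy for Brittle Non-Euclidean Bodies]{Minimal Energy for Brittle Non-Euclidean Elastic Bodies in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An elastic body with a curved reference metric can release its residual stress by breaking. We determine its minimal Griffith energy to leading order as the toughness $\gamma$ tends to zero, in geometrically nonlinear elasticity, in every dimension and with no assumption on the cracks. The energy is $\gamma^{4/5}$ times the integral of a $\frac25$-homogeneous function of the Riemann tensor, which is given by a cell formula and vanishes only at zero. The same function gives the limiting density of cracks. We also obtain the asymptotics of the least distortion that can be reached with cuts of a given area, and the scaling law for geometrically frustrated assemblies of prescribed volume. The lower bound rests on a rigidity estimate along segments.
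\end{abstract}

\maketitle

\section{Introduction}

We study elastic bodies whose preferred metric is curved, so that they have no stress-free configuration in Euclidean space. Such metrics describe differential growth, drying and thermal expansion, as well as assemblies of particles which do not fit together. The body can lower its elastic energy by creating surface, either by cracking or by growing in a slender shape. The same competition arises when a curved surface is cut open to be laid flat.

A fragment of width $w$ and curvature $K$ carries a strain of order $|K|w^2$. If surface costs $\gamma$ per unit area, the energy per unit volume is about $|K|^2w^4+\gamma/w$. This suggests the width $(\gamma/|K|^2)^{1/5}$ and the energy density $\gamma^{4/5}|K|^{2/5}$. In the physics of geometric frustration this law is obtained by comparing particular shapes, such as discs and ribbons \cite{SG,MPNM,Gr,HG}. Our aim is to prove it among all configurations, with the sharp constant, and to find where the cracks are located.

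\subsection{Model and main results}

Let $(M,g)$ be a smooth, compact, connected and oriented Riemannian manifold of dimension $n\ge2$, possibly with smooth boundary. The stored energy is a Borel function $W:\R^{n\times n}\to[0,\infty]$ which is $C^2$ near $\Id$ and satisfies, for some $c>0$,
\begin{equation}\label{W}
W(\Id)=0,\qquad W(F)\ge c\dist^2(F,\SO(n)),\qquad W(OFO')=W(F)
\end{equation}
for all $F$ and all $O,O'\in\SO(n)$. For $y:M\to\R^n$ we evaluate $W(dy)$ in any positively oriented orthonormal frame. We write the toughness as $\gamma=h^5$ and consider the Griffith energy
\[
\EE_h[y]:=\int_M W(dy)\,d\vol+h^5\,\HH(J_y),\qquad y\in SBV(M;\R^n).
\]
The jump set $J_y$ is the crack.

Let $K$ be an algebraic curvature tensor on $\R^n$, with the sign convention that $K_{1212}$ is a sectional curvature. We set
\[
S_K(x)_{ij}:=-\frac16\sum_{k,l}K_{ikjl}x_kx_l,\qquad \QQ(F):=\frac12D^2W(\Id)[F,F].
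\]
In normal coordinates at a point with curvature $K$ one has $g^{1/2}=\Id+S_K+O(|x|^3)$. By \eqref{W}, $\QQ(F)$ depends only on the symmetric part of $F$ and is positive definite on symmetric matrices. With $Q_L:=(-L/2,L/2)^n$ we define
\begin{equation}\label{cell}
m(K,L):=\inf_{u\in GSBD^2(Q_L)}\int_{Q_L}\QQ(e(u)-S_K)\,dx+\HH(J_u),\qquad
\Phi(K):=\lim_{L\to\infty}\frac{m(K,L)}{L^n}.
\end{equation}
Lemma \ref{lem-cell} shows that the limit exists, that $\Phi$ is continuous, even, invariant under rotations and $\frac25$-homogeneous, and that $\Phi(K)\sim|K|^{2/5}$. Thus $\Phi(\Rm)$ is a continuous function on $M$, where $\Rm$ is the Riemann tensor.

\begin{theorem}[Ground state energy and crack density]\label{thm-main}
We have
\begin{equation}\label{main}
\lim_{h\to0}\ h^{-4}\inf\EE_h=\int_M\Phi(\Rm)\,d\vol .
\end{equation}
If $\EE_h[y_h]=\inf\EE_h+o(h^4)$, then, as measures on $M$,
\begin{equation}\label{density}
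h^{-4}W(dy_h)\vol\ \wsto\ \tfrac15\Phi(\Rm)\vol,\qquad
h\,\HH\res J_{y_h}\ \wsto\ \tfrac45\Phi(\Rm)\vol .
\end{equation}
\end{theorem}

A flat manifold is covered by finitely many isometric charts, so its minimal energy is $O(\gamma)$. Every other metric has minimal energy of exact order $\gamma^{4/5}$. For a surface with Gauss curvature $\kappa$ we get $\Phi=c_W|\kappa|^{2/5}$, with the same constant $c_W>0$ for both signs of $\kappa$.

The theorem also answers the cutting problem in its constrained form.

\begin{corollary}[Least distortion for given cuts]\label{cor-cuts}
If $g$ is not flat, then
\[
\lim_{\ell\to\infty}\ \ell^4\inf\Big\{\int_MW(dy)\,d\vol:\ \HH(J_y)\le\ell\Big\}
=\frac{4^4}{5^5}\Big(\int_M\Phi(\Rm)\,d\vol\Big)^5 .
\]
\end{corollary}

In a frustrated assembly the shape of the body is free as well. For a set $A\subset M$ of finite perimeter and a bounded $y\in SBV(M;\R^n)$ let
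\[
\GG_h[A,y]:=\int_AW(dy)\,d\vol+h^5\big(\HH(\partial^*A)+2\HH(J_y\cap A^1)\big),
\]
where $A^1$ is the set of points of density one.

\begin{theorem}[Scaling for frustrated assemblies]\label{thm-iso}
Suppose that $M$ has no boundary and that $\Rm$ vanishes nowhere. Then for $0<h\le1$ and $0<V\le\frac12|M|$,
\[
\inf_{|A|=V,\ y}\GG_h[A,y]\ \sim\
\begin{cases}h^5V^{\frac{n-1}n}&\text{for }V\le h^n,\\ h^4V&\text{for }V\ge h^n.\end{cases}
\]
\end{theorem}

We do not evaluate the cell formula. For $n=2$ and $W=\dist^2(\cdot,\SO(2))$, parallel ribbons of width $w$ have energy density $\kappa^2w^4/720+1/w$, so $c_W\le\frac54\,180^{-1/5}$. We do not know whether equality holds. Also, Theorem \ref{thm-main} does not require $y$ to be injective. Theorem \ref{thm-iso} holds with or without this requirement.

\subsection{Ideas of the proof}

On a cube of side $Lh$ the metric differs from the Euclidean one by $O(h^2)$. The lower bound therefore reduces to linearizing the Griffith energy at strain $\eps=h^2$. The rescaled cracks are arbitrary and their area is not small. To obtain \eqref{main} we must not lose any constant factor in this area.

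Put $u=(y-x)/\eps$, fix a direction $\xi$, and let $b=\beta(\xi\cdot u)$ with $\beta$ increasing and $|\beta|\le\frac12$. A rotation cannot lengthen the projection of a segment. This bounds the derivative of $b$ in direction $\xi$ from above by the strain and the crack measure. The opposite bound should come from segments in the deformed body. Since $y$ need not be invertible, we replace their preimages by the vector field $\adj(\nabla y)\xi$, which is divergence free away from the crack. Its flux through the crack is not controlled by the energy. However, after averaging on a scale $r$ with $\eps^2\ll r\ll\eps$, the crack contributes at most its area (Lemma \ref{lem-piola}). The two bounds together give rigidity along segments (Lemma \ref{lem-segment}), and from it the linearization.

The upper bound glues almost optimal cells. The ratio $1:4$ in \eqref{density} is found by varying the weight of the elastic term in the lower bound.

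\subsection{Relation to the literature}

For unbroken bodies, zero elastic energy forces the metric to be flat \cite{LP}. Maor and Shachar \cite{MS} proved that a ball of small radius $r$ has energy per unit volume $r^4$ times a squared norm of the curvature, to leading order. Theirs is the closest earlier result, and the expansion in normal coordinates in Proposition \ref{prp-local} follows it. Frustrated ribbons of prescribed geometry are treated in \cite{MM}. In these works the shape is given. We know of no published ansatz-free bound of order $\gamma^{4/5}$ when the cracks or the shape are free.

The variational model of fracture is that of \cite{FM}. Optimal cuts for flattening surfaces are computed numerically in \cite{SC}. A limiting density governed by a cell problem, as in \eqref{density}, was found by Buttazzo and Santambrogio \cite{BS} for long connected Dirichlet sets in a scalar problem.

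Friedrich \cite{Fr17} linearized Griffith energies in the plane, under a uniform bound on deformations and their gradients. In higher dimensions this was done after adding a second gradient \cite{Fr20} or, for voids, a curvature term \cite{FKZ}. Our energy has no such terms, so we prove the statement we need in Proposition \ref{prp-lin}.

Two-sided length bounds on segments that avoid a set of small perimeter come from two-well rigidity \cite{CS,JL}. The version which combines one-sided bounds for a map and for its inverse appears, for bi-Lipschitz maps, in \cite[Lemma 2.3]{AKKR}. The compactness argument in Lemma \ref{lem-compact} adapts that of Almi and Tasso \cite{AT}. The passage from local to global bounds in Theorem \ref{thm-iso} is a single-scale version of the covering argument in \cite{KK}.

\subsection{Notation}

We write $a\lesssim b$ if $a\le Cb$ with $C$ depending only on $(M,g)$ and $W$, and $a\sim b$ if also $b\lesssim a$. Volume is denoted by $|\cdot|$. We refer to \cite{AFP} for $SBV$ and to \cite{DM} for $GSBD$. The space $GSBD^2$ consists of those $u\in GSBD$ with symmetric gradient $e(u)\in L^2$ and $\HH(J_u)<\infty$. The approximate gradient is $\nabla$ and the distributional derivative is $D$. Inclusions between jump sets hold up to $\HH$-null sets. A rigid motion is a map $x\mapsto Ox+c$ with $O\in\SO(n)$.

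For a unit vector $\xi$ and $z\in\xi^\perp$ we set $U_z:=\{t:z+t\xi\in U\}$ and $f_z(t):=f(z+t\xi)$. We use the countable family
\[
\BB:=\Big\{s\mapsto\tfrac1\pi\arctan(k(s-q)):\ k\in\mathbb N,\ k\ge1,\ q\in\mathbb Q\Big\},
\]
with $\beta(\pm\infty)=\pm\frac12$ and $\beta'(\pm\infty)=0$. We fix $0\le\psi\in C_c^\infty(B_1)$ with integral one and put $\psi_r:=r^{-n}\psi(\cdot/r)$. The published results (F1)--(F6) are stated in Appendix \ref{app}.

\section{Rigidity}\label{sec-rig}

In this section $U\subset\R^n$ is an open ball or cube. We begin with two auxiliary lemmas. In the first one it is essential that the exponent of the crack area exceeds one.

\begin{lemma}[Lipschitz approximation]\label{lem-lip}
Let $v\in SBV(B_3;\R^{n+1})$ and $\lambda>0$. There is a $C\lambda$-Lipschitz map $\tilde v$, with $C=C(n)$, such that
\[
|\{v\ne\tilde v\}\cap B_1|\le C\,\HH(J_v)^{\frac n{n-1}}+\frac C\lambda\int_{\{|\nabla v|>\lambda\}}|\nabla v|\,dx .
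\]
\end{lemma}

\begin{proof}
Let $\eta$ be the constant of (F1) for $\theta=2^{-n-2}$. Call a Lebesgue point $x\in B_1$ of $v$ good if, for all $r\le2$,
\[
\HH(J_v\cap B_r(x))\le\eta r^{n-1}\qquad\text{and}\qquad\int_{B_r(x)}|\nabla v|\le2\lambda|B_r| .
\]
By Vitali's lemma, the points violating the first condition are covered by balls with $\sum r_i^{n-1}\le C\HH(J_v)$. Hence $\sum r_i^n\le C\HH(J_v)^{n/(n-1)}$. The weak maximal inequality controls the points violating the second condition. So the bad points satisfy the asserted volume bound.

For good $x$ and $r\le2$, (F1) gives a constant $c_{x,r}$ with $|v-c_{x,r}|\le C\lambda r$ outside a fraction $\theta$ of $B_r(x)$. By the choice of $\theta$ we get $|c_{x,r}-c_{x,r/2}|\le C\lambda r$. As $c_{x,r}\to v(x)$ for $r\to0$, it follows that $|c_{x,r}-v(x)|\le C\lambda r$. If $x,x'$ are good and $r=|x-x'|$, then $B_r(x)\cap B_r(x')$ contains a ball of radius $r/2$, so $|c_{x,r}-c_{x',r}|\le C\lambda r$. Thus $v$ is $C\lambda$-Lipschitz on the good set, and we take a Lipschitz extension.
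\end{proof}

\begin{lemma}[Piecewise constant limits]\label{lem-piecewise}
Let $y_j\in SBV(U;\R^n)$ and $b_j\in SBV(U;[-\frac12,\frac12])$ satisfy $J_{b_j}\subset J_{y_j}$ and
\[
\|\dist(\nabla y_j,\SO(n))\|_{L^2}+\|\nabla b_j\|_{L^2}\to0,\qquad\sup_j\HH(J_{y_j})<\infty,\qquad\HH\res J_{y_j}\wsto\mu .
\]
Then a subsequence satisfies $\nabla y_j\to R$ and $b_j\to b$ in $L^2$. The field $R$ has values in $\SO(n)$ and is constant on the sets of a Caccioppoli partition. Moreover $b\in SBV(U)$, $\nabla b=0$ and $\HH\res(J_R\cup J_b)\le\mu$.
\end{lemma}

\begin{proof}
We may assume $\nabla y_j\wto R$ and $b_j\wto b$ in $L^2$. Fix $T\in\mathbb N$. Replace each component $y_j^i$ by $y_j^i-T\lfloor y_j^i/T+s\rfloor$ with $s\in(0,1)$. This function is bounded by $T$ and has the same approximate gradient. By the coarea formula we can choose $s$ so that it lies in $SBV$ and the additional jump set has area at most $\|\nabla y_j^i\|_{L^1}/T\le C/T$.

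By (F2) and a diagonal argument, for every $T$ the modified pairs converge in $L^1$ to some $(y^T,b)\in SBV$. We have $\nabla y^T=R$, $\nabla b=0$ and
\begin{equation}\label{jumpT}
\HH((J_{y^T}\cup J_b)\cap V)\le\mu(\overline V)+C/T\qquad\text{for open }V\Subset U.
\end{equation}
By (F2) and (F3), the quasiconvex envelope of $\dist^2(\cdot,\SO(n))$ vanishes at $R(x)$ for a.e.\ $x$, and hence $R\in\SO(n)$. Therefore $\|\nabla y_j\|_{L^2}\to\|R\|_{L^2}$, and the convergence is strong.

By (F3), $y^T$ is a rigid motion on each set of a Caccioppoli partition. Two rigid motions with different rotations agree at most on an affine space of dimension $n-2$. Thus $J_R\subset J_{y^T}$, and the last assertion follows from \eqref{jumpT} as $T\to\infty$.
\end{proof}

For $y\in SBV$ and a unit vector $\xi$ we define the bounded vector field
\[
X[y]:=\chi_{\{\dist(\nabla y,\SO(n))\le1/2\}}\,\adj(\nabla y)\,\xi ,
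\]
where $F\adj F=(\det F)\Id$. In the next estimate the coefficient of the first term on the right is exactly one.

\begin{lemma}[Piola identity with cracks]\label{lem-piola}
For every $\eta>0$ there is $k\ge1$ with the following property. Let $y\in SBV(B_3;\R^n)$ and $b\in SBV(B_3;[-\frac12,\frac12])$ satisfy $J_b\subset J_y$ and $|\nabla b|\le\frac1k(1+|\nabla y|)$. Then for every unit vector $\xi$,
\[
\Big|\int X[y]\cdot\nabla(b\psi)\,dx\Big|\le\int_{J_y}\psi\,d\HH+\eta\,\HH(J_y)+k\int_{B_3}\dist^2(\nabla y,\SO(n))\,dx .
\]
\end{lemma}

\begin{proof}
Denote the left-hand side by $\Lambda$, the last integral by $\delta$, and put $\sigma:=\HH(J_y)$. The integrand of $\Lambda$ is bounded, so $\Lambda\le C_0$ with $C_0$ independent of $k$.

\emph{Step 1: Small cracks.} Apply Lemma \ref{lem-lip} to $v=(y,b)$ with $\lambda=3+2\sqrt n$. Where $|\nabla v|>\lambda$ we have $\dist(\nabla y,\SO(n))>1$ and $|\nabla v|\le C\dist^2(\nabla y,\SO(n))$. We obtain a $C$-Lipschitz pair $(\tilde y,\tilde b)$, and by truncation we may assume $|\tilde b|\le\frac12$. The classical Piola identity gives
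\[
\int\adj(\nabla\tilde y)\xi\cdot\nabla(\tilde b\psi)\,dx=0 .
\]
This integrand is bounded. It agrees with that of $\Lambda$ a.e.\ on the set where $v=\tilde v$ and $\dist(\nabla y,\SO(n))\le\frac12$. Hence
\begin{equation}\label{small}
\Lambda\le C_1\big(\sigma^{\frac n{n-1}}+\delta\big).
\end{equation}

\emph{Step 2: Compactness.} Suppose that for every $k$ the claim fails for some $(y_k,b_k,\xi_k)$. Then $\sigma_k\le C_0/\eta$ and $\delta_k\le C_0/k$. For $k\ge C_1$, \eqref{small} gives $\eta\sigma_k<C_1\sigma_k^{n/(n-1)}$, so $\sigma_k\ge c>0$. Along a subsequence, $\xi_k\to\xi$ and Lemma \ref{lem-piecewise} applies. It follows that
\[
\Lambda_k\to\Big|\int bR^T\xi\cdot\nabla\psi\,dx\Big| .
\]
The field $bR^T\xi$ belongs to $SBV$, has zero approximate gradient and has length at most $\frac12$. Its jumps have length at most one, so $|\dv(bR^T\xi)|\le\mu$. Thus $\lim\Lambda_k\le\int\psi\,d\mu$. The failure of the claim gives $\lim\Lambda_k\ge\int\psi\,d\mu+\eta c$, a contradiction.
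\end{proof}

We now consider $y_j\in SBV(U;\R^n)$ and positive numbers $\eps_j\to0$ with
\begin{equation}\label{bounded}
\sup_j\Big(\eps_j^{-2}\int_U\dist^2(\nabla y_j,\SO(n))\,dx+\HH(J_{y_j})\Big)<\infty .
\end{equation}
Let $R_j(x)$ be a measurably chosen rotation closest to $\nabla y_j(x)$. Then
\begin{equation}\label{polar}
\nabla y_j=R_j(\Id+\eps_jE_j),\qquad E_j=E_j^T,\qquad\eps_j|E_j|=\dist(\nabla y_j,\SO(n)).
\end{equation}
By Lemma \ref{lem-piecewise}, after passing to a subsequence,
\begin{equation}\label{limits}
E_j\wto E\ \text{ in }L^2,\qquad\mu_j:=\HH\res J_{y_j}\wsto\mu,\qquad R_j\to R\ \text{ in }L^2,\qquad\HH\res J_R\le\mu .
\end{equation}
The next two lemmas assume \eqref{bounded}--\eqref{limits} and concern the displacements $u_j(x):=(y_j(x)-x)/\eps_j$.

\begin{lemma}[Compactness of displacements]\label{lem-compact}
There are a subsequence, a measurable set $P\subset U$ and a map $u:P\to\R^n$ such that:
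\begin{enumerate}
\item[(i)] $u_j\to u$ a.e.\ on $P$, and $|u_j|\to\infty$ a.e.\ on $U\setminus P$;
\item[(ii)] for a.e.\ unit vector $\xi$, the functions $\xi\cdot u_j$ converge a.e.\ to some $w^\xi:U\to[-\infty,\infty]$, which is infinite a.e.\ on $U\setminus P$;
\item[(iii)] $R=\Id$ a.e.\ on $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta\in\BB$, $|\xi|\le2$ and $b_j:=\beta(\xi\cdot u_j)$. By \eqref{polar},
\begin{equation}\label{direct}
\xi\cdot\nabla b_j=\beta'(\xi\cdot u_j)\Big(R_j^T\xi\cdot E_j\xi-\frac{|R_j\xi-\xi|^2}{2\eps_j}\Big).
\end{equation}
The jumps of $b_j$ have size at most one. Hence, as measures,
\begin{equation}\label{forward}
D_\xi b_j\le\beta'(\xi\cdot u_j)\,R_j^T\xi\cdot E_j\xi\,dx+|\xi|\,\mu_j .
\end{equation}
The right-hand side has bounded mass and $|b_j|\le\frac12$. Testing with a cutoff function, we find
\begin{equation}\label{variation}
|D_\xi b_j|(V)\le C(V,\beta)\qquad\text{for }V\Subset U,
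\end{equation}
uniformly in $j$ and $|\xi|\le2$.

Put $f_j(x,\xi):=\frac1\pi\arctan(\xi\cdot u_j(x))$. As a function of $\xi$ it is bounded and monotone on every line, so
\begin{equation}\label{inxi}
\int_{B_1}|f_j(x,\xi+\zeta)-f_j(x,\xi)|\,d\xi\le C|\zeta| .
\end{equation}
For a small vector $v\ne0$ let $t:=|v|^{1/2}$ and $\xi':=\xi+v/t$. We compare the values of $f_j$ successively at
\[
(x,\xi),\quad(x-t\xi,\xi),\quad(x-t\xi,\xi'),\quad(x+v,\xi'),\quad(x+v,\xi).
\]
Since $x+v=x-t\xi+t\xi'$, the first and third steps are controlled by \eqref{variation}. The other two are controlled by \eqref{inxi}. This gives
\[
\int_V\int_{B_1}|f_j(x+v,\xi)-f_j(x,\xi)|\,d\xi\,dx\le C(V)|v|^{1/2}.
\]
By the Fr\'echet--Kolmogorov theorem, a subsequence of $f_j$ converges a.e.\ on $U\times B_1$.

Thus for a.e.\ $x$, the sequence $\xi\cdot u_j(x)$ converges in $[-\infty,\infty]$ for a.e.\ $\xi$. The vectors $\xi$ for which it has a finite limit form a linear space. Let $P$ be the set of $x$ for which this space is $\R^n$. Then (i) and (ii) follow from Fubini's theorem. Finally, \eqref{direct} and \eqref{variation} give $\int_V\beta'(\xi\cdot u_j)|R_j\xi-\xi|^2\le C\eps_j$. As $\beta'>0$ on $\R$, this proves (iii).
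\end{proof}

For a unit vector $\xi$ we disintegrate $\mu$ along the lines parallel to $\xi$. That is, we write $\mu=\int_{\xi^\perp}\mu_z\,dz+\mu^s$, where $\mu^s\ge0$ is carried by a null family of lines. For a.e.\ $z$ the set
\[
\Sigma_z:=\{t\in U_z:\ \mu_z(\{t\})\ge1\}
\]
is finite, and
\begin{equation}\label{count}
\int_{\xi^\perp}\#(\Sigma_z\cap V_z)\,dz\le\mu(V)\qquad\text{for open }V\subset U .
\end{equation}
The central result of this section is that the limit is linearly elastic between the points of $\Sigma_z$.

\begin{lemma}[Rigidity along segments]\label{lem-segment}
Let $P$ and $u$ be as in Lemma \ref{lem-compact}. For a.e.\ unit vector $\xi$, a.e.\ $z\in\xi^\perp$ and every component $I$ of $U_z\setminus\Sigma_z$, one of the following holds:
\begin{enumerate}
\item[(i)] $|I\cap P_z|=0$;
\item[(ii)] $|I\setminus P_z|=0$, and $(\xi\cdot u)_z\in H^1(I)$ with derivative $(E\xi\cdot\xi)_z$.
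\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\xi$ as in Lemma \ref{lem-compact} (ii) and $\beta\in\BB$. Put
\[
b_j:=\beta(\xi\cdot u_j),\qquad b:=\beta(w^\xi),\qquad f:=\beta'(w^\xi)\,E\xi\cdot\xi,\qquad\lambda:=D_\xi b-f\,dx .
\]

\emph{Step 1: Segments in the reference configuration.} We have $\beta'(w^\xi)=0$ outside $P$ and $R=\Id$ on $P$. Hence $\beta'(\xi\cdot u_j)R_j\to\beta'(w^\xi)\Id$ in $L^2$. Passing to the limit in \eqref{forward} gives
\begin{equation}\label{above}
\lambda\le\mu .
\end{equation}
In particular $\lambda$ is a Radon measure in $U$.

\emph{Step 2: Segments in the deformed configuration.} Let $X_j:=X[y_j]$ and $F_j:=\Id+\eps_jE_j$. On the set $\{\eps_j|E_j|\le\frac12\}$ we have $\det F_j>0$ and $X_j=\adj(F_j)R_j^T\xi$. Using $\xi\cdot R_j^T\xi\le1$, we find there
\begin{align*}
\eps_j\,X_j\cdot\nabla(\xi\cdot u_j)&=\det F_j-\xi\cdot\adj(F_j)R_j^T\xi\\
&\ge\xi\cdot\big((\det F_j)\Id-\adj F_j\big)R_j^T\xi=\eps_j\,\xi\cdot\adj(F_j)E_jR_j^T\xi .
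\end{align*}
Therefore
\begin{equation}\label{inverse}
X_j\cdot\nabla b_j\ge f_j:=\chi_{\{\eps_j|E_j|\le1/2\}}\,\beta'(\xi\cdot u_j)\,\xi\cdot\adj(F_j)E_jR_j^T\xi .
\end{equation}
The coefficients of $E_j$ in $f_j$ are bounded and converge in measure. Thus $f_j\wto f$ in $L^2$. Also $X_j\to R^T\xi$ in $L^2$.

Let $0\le\varphi\in C_c^\infty(U)$, $\eta>0$ and $r_j:=\eps_j^{3/2}$. For $x$ in the support of $\varphi$ consider the rescaled pair $r_j^{-1}y_j(x+r_j\,\cdot)$ and $b_j(x+r_j\,\cdot)$. Since
\[
r_j|\nabla b_j|\le\eps_j^{1/2}\|\beta'\|_\infty(1+|\nabla y_j|),
\]
Lemma \ref{lem-piola} applies to it for large $j$. Scaling back, we obtain
\[
\int X_j\cdot\nabla\big(b_j\psi_{r_j}(\cdot-x)\big)\le\int\psi_{r_j}(\cdot-x)\,d\mu_j+\frac\eta{r_j^n}\mu_j(B_{3r_j}(x))+\frac{k\eps_j^2}{r_j^{n+1}}\int_{B_{3r_j}(x)}|E_j|^2 .
\]
We multiply by $\varphi(x)$ and integrate. With $\varphi_j:=\varphi*\psi_{r_j}$, \eqref{inverse} and \eqref{bounded} yield
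\[
\int b_jX_j\cdot\nabla\varphi_j+\int f_j\varphi_j\le\int\varphi_j\,d\mu_j+C\big(\eta+k\eps_j^{1/2}\big).
\]
Let $j\to\infty$ and then $\eta\to0$. The result is $\dv(bR^T\xi)-f\,dx\ge-\mu$, that is,
\begin{equation}\label{below}
\lambda+\dv Z\ge-\mu,\qquad Z:=b\,(R^T\xi-\xi).
\end{equation}

\emph{Step 3: Removal of $\dv Z$.} By \eqref{above} and \eqref{below}, $\dv Z$ is a Radon measure. We have $|Z|\le1$, and $Z=0$ on the set $A:=\{R=\Id\}$, which has finite perimeter. Let $\chi_r:=\chi_A*\psi_r$. For $\varphi\in C_c^1(U)$,
\[
\Big|\int\varphi\chi_r\,d(\dv Z)\Big|\le\int|\chi_rZ||\nabla\varphi|\,dx+\int|\varphi||\nabla\chi_r|\,dx .
\]
As $r\to0$, the upper limit of the right-hand side is at most $\int|\varphi|\,d|D\chi_A|$. Along a sequence, $\chi_r$ converges weakly$^*$ in $L^\infty(|\dv Z|)$ to a function $\vartheta\ge0$ which equals one on $A^1$. Hence $\vartheta|\dv Z|\le|D\chi_A|$. Since $|D\chi_A|(A^1)=0$, the measure $\dv Z$ vanishes on $A^1$. Now \eqref{above} and \eqref{below} give
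\begin{equation}\label{twosided}
|\lambda|\res A^1\le\mu .
\end{equation}

\emph{Step 4: Slicing.} We use the slicing theory of \cite[Section 3.11]{AFP}. Since $D_\xi b$ is a measure and $\BB$ is countable, \eqref{twosided} implies that for a.e.\ $z$ and all $\beta\in\BB$,
\[
\big|D\beta(w^\xi_z)-\beta'(w^\xi_z)(E\xi\cdot\xi)_z\,dt\big|\le\mu_z\qquad\text{on }(A^1)_z .
\]
By $\HH\res J_R\le\mu$ and the area formula, the jumps of $R_z$ lie in $\Sigma_z$ for a.e.\ $z$. So $R_z$ is constant on $I$. If the constant is not $\Id$, then (i) holds by Lemma \ref{lem-compact} (iii). Otherwise $I\subset(A^1)_z$, because on a.e.\ line the precise representative of $\chi_A$ is continuous away from the jumps of its slice \cite[Theorem 3.108]{AFP}. All atoms of $\mu_z$ in $I$ are smaller than one, and Lemma \ref{lem-1d} gives the alternative.
\end{proof}

So far $P$ may be empty. The last lemma provides rigid motions relative to which it is not.

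\begin{lemma}[Rigidity for small cracks]\label{lem-small}
There are $\eta,C>0$, depending only on $n$, with the following property. If $y\in SBV(B_1;\R^n)$, $0<\eps\le\eta$, $\HH(J_y)\le\eta$ and $\|\dist(\nabla y,\SO(n))\|_{L^2}\le\eps$, then some rigid motion $a$ satisfies
\[
|\{|y-a|\le C\eps\}|\ge\tfrac12|B_1| .
\]
\end{lemma}

\begin{proof}
Let $d(y)$ be the infimum of all $t>0$ such that $|\{|y-a|\le t\}|\ge\frac12|B_1|$ for some rigid motion $a$. If the lemma fails, there are $y_j$ with $d_j:=d(y_j)>0$ and
\[
\HH(J_{y_j})\to0,\qquad\|\dist(\nabla y_j,\SO(n))\|_{L^2}=o(\min\{1,d_j\}).
\]
By Lemma \ref{lem-piecewise}, a subsequence of $\nabla y_j$ converges in $L^2$ to a constant rotation $O$. Applying (F1) to $y_j-Ox$ shows that $d_j\to0$. After composing $y_j$ with rigid motions, we have $|y_j-x|\le2d_j$ on at least half of $B_1$.

We apply Lemmas \ref{lem-compact} and \ref{lem-segment} with $\eps_j:=d_j$. Here $E=0$, $\mu=0$ and $|P|\ge\frac12|B_1|$. Almost every chord of $B_1$ lies, up to a null set, in $P$ or in its complement. Thus $D\chi_P=0$ and $P=B_1$. By Lemma \ref{lem-gsbd} and (F5), $u\in H^1$ and $e(u)=0$. So $u(x)=Nx+c$ with $N$ skew-symmetric. The rigid motions $a_j(x):=\exp(d_jN)x+d_jc$ satisfy $(y_j-a_j)/d_j\to0$ a.e. This contradicts the definition of $d_j$.
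\end{proof}

\section{The Minimal Energy of a Small Cube}\label{sec-local}

We first combine the results of Section \ref{sec-rig} into a linearization which loses no crack area. We then identify the energy of a small cube in $M$ with the cell problem \eqref{cell}.

\begin{proposition}[Linearization]\label{prp-lin}
Under \eqref{bounded}--\eqref{limits} there is $u\in GSBD^2(U)$ with
\[
e(u)=E\qquad\text{and}\qquad\HH(J_u)\le\mu(U)\le\liminf_{j\to\infty}\HH(J_{y_j}).
\]
\end{proposition}

\begin{proof}
If $a_j$ are rigid motions, replacing $y_j$ by $a_j^{-1}\circ y_j$ changes neither $E_j$ nor $\mu_j$. Call $P$ a \emph{piece} for a subsequence if, for some $a_j$, the maps $a_j^{-1}\circ y_j$ satisfy \eqref{limits} and the conclusions of Lemma \ref{lem-compact} with this set. Then $|y_j-a_j|/\eps_j$ stays bounded at a.e.\ point of $P$ and diverges a.e.\ outside $P$.

\emph{Step 1: Two pieces for the same subsequence are equal or disjoint, up to null sets.} If they overlap in positive measure, the affine maps $(a_j-a_j')/\eps_j$ are bounded at $n+1$ affinely independent points. They are then bounded on $U$, and the pieces coincide.

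\emph{Step 2: Existence of pieces.} Let $G\subset U$ have positive measure, and let any subsequence be given. Almost every $x\in G$ is a density point of $G$ with $\mu(\overline{B_r(x)})=o(r^{n-1})$. So there is a ball $B\Subset U$ of radius $r$ with $|G\cap B|>\frac34|B|$ and $\mu(\overline B)<\eta r^{n-1}$, where $\eta$ is taken from Lemma \ref{lem-small}. For large $j$, that lemma gives rigid motions $a_j$ with $|y_j-a_j|\le C(r)\eps_j$ on half of $B$. Along a further subsequence we obtain a piece $P$ with $|P\cap B|\ge\frac12|B|$. Hence $|P\cap G|>0$.

\emph{Step 3: Exhaustion.} Choose nested subsequences and disjoint pieces $P_1,P_2,\dots$ inductively. At each stage, consider the pieces for further subsequences which are disjoint from those already chosen. Take one whose volume is at least half the supremum of their volumes, and stop if none has positive volume. If the process does not stop, then $|P_i|\to0$, and we pass to a diagonal subsequence.

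Suppose that $U\setminus\bigcup_iP_i$ has positive measure. By Steps 1 and 2 there is a further piece $P$ of positive volume which is disjoint from all $P_i$. Then the process did not stop and $|P_i|\ge\frac12|P|$ for all $i$, which is impossible. So the $P_i$ cover almost all of $U$.

\emph{Step 4: Conclusion.} On $P_i$ define $u$ as the corresponding limit in Lemma \ref{lem-compact}. The sets $\Sigma_z$ do not depend on $i$. By Lemma \ref{lem-segment}, for a.e.\ $\xi$ and $z$ each component of $U_z\setminus\Sigma_z$ lies in a single piece, up to a null set. On this component $(\xi\cdot u)_z$ is an $H^1$ function with derivative $(E\xi\cdot\xi)_z$. The claim follows from \eqref{count} and Lemma \ref{lem-gsbd}.
\end{proof}

\begin{lemma}[Cell formula]\label{lem-cell}
The function $m(\cdot,L)$ is continuous, and $m(K,L)>0$ for $K\ne0$. The limit in \eqref{cell} exists, and
\begin{equation}\label{rate}
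\Phi(K)-\frac nL\le\frac{m(K,L)}{L^n}\le\Phi(K).
\end{equation}
The function $\Phi$ is continuous and invariant under rotations. It satisfies $\Phi(sK)=|s|^{2/5}\Phi(K)$ for $s\in\R$, and $\Phi(K)\sim|K|^{2/5}$.
\end{lemma}

\begin{proof}
The choice $u=0$ shows that $m$ is finite. By the triangle inequality,
\[
\big|\sqrt{m(K,L)}-\sqrt{m(K',L)}\big|^2\le\int_{Q_L}\QQ(S_{K-K'})\,dx ,
\]
which gives continuity.

Suppose $m(K,L)=0$. By (F5), applied to a minimizing sequence, there are $v_j\in H^1$ with $e(v_j)\wto S_K$ in $L^2$. The Saint-Venant operator
\[
(\inc S)_{ikjl}:=\partial_k\partial_jS_{il}+\partial_i\partial_lS_{kj}-\partial_k\partial_lS_{ij}-\partial_i\partial_jS_{kl}
\]
vanishes on symmetric gradients, and $\inc S_K=K$. Thus $K=0$.

The difference $S_K(\cdot+x_0)-S_K$ is an affine symmetric field. It is therefore the symmetric gradient of a polynomial, and the infimum in \eqref{cell} is the same on all translates of $Q_L$. By restricting competitors to subcubes, and by gluing competitors along the faces of subcubes, we get
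\[
k^nm(K,L)\le m(K,L')\le(k+1)^n\big(m(K,L)+nL^{n-1}\big)\qquad\text{for }kL\le L'\le(k+1)L .
\]
This proves the existence of the limit and \eqref{rate}. The convergence is uniform in $K$, so $\Phi$ is continuous.

A large cube is filled, up to a boundary layer, by disjoint rotated copies of $Q_L$. Restricting competitors to these copies gives $\Phi(K)\ge\Phi(K')$ for every rotation $K'$ of $K$, and hence equality. The substitution $u(x)=s^{-1/2}v(sx)$ shows that $m(s^{5/2}K,L)=s^{1-n}m(K,sL)$ for $s>0$. Also $m(-K,L)=m(K,L)$. This gives the homogeneity. The last claim follows because $\Phi$ is continuous and positive on $\{|K|=1\}$.
\end{proof}

If $M$ has a boundary, we regard it as a subset of a Riemannian manifold without boundary. Let $p:\R^n\to T_xM$ be a positively oriented orthonormal frame, and let $K_p$ be the Riemann tensor in this frame. For small $r$ we define the cube
\[
\mathcal C(p,r,L):=\{\exp_x(r\,pz):\ z\in Q_L\}.
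\]

\begin{proposition}[Local energy]\label{prp-local}
Fix $L,t>0$. Then, uniformly for $p$ in compact sets of frames,
\[
\lim_{r\to0}\ r^{-n-4}\inf_{y\in SBV(\mathcal C(p,r,L);\R^n)}\Big\{t\int_{\mathcal C(p,r,L)}W(dy)\,d\vol+r^5\HH(J_y)\Big\}=m(\sqrt t\,K_p,L).
\]
The same holds if the infimum is restricted to bounded maps.
\end{proposition}

\begin{proof}
Since $m(\cdot,L)$ is continuous, it suffices to consider sequences $r_j\to0$ and $p_j\to p$. Put $K:=K_p$ and $\eps_j:=r_j^2$.

\emph{Step 1: Rescaling.} Pull back to $Q_L$, and divide lengths and deformations by $r_j$. The metric becomes $A_j^2$, where $A_j=\Id+\eps_jS_K+o(\eps_j)$ uniformly. Up to a factor $1+o(1)$, the normalized energy is
\[
\mathcal F_j[y]:=\frac t{\eps_j^2}\int_{Q_L}W(\nabla y\,A_j^{-1})\,dx+\HH(J_y).
\]
Multiplying competitors by $\sqrt t$, we see that $m(\sqrt t\,K,L)$ is the infimum over $GSBD^2(Q_L)$ of
\[
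\mathcal F[u]:=t\int_{Q_L}\QQ(e(u)-S_K)\,dx+\HH(J_u).
\]

\emph{Step 2: Upper bound.} By (F6) we may restrict this infimum to bounded $u\in SBV$ with bounded $\nabla u$. For such $u$, Taylor's formula gives $\mathcal F_j[x+\eps_ju]\to\mathcal F[u]$.

\emph{Step 3: Lower bound.} Let $y_j$ be almost minimizers, and pass to a subsequence along which $\mathcal F_j[y_j]$ tends to its lower limit. By \eqref{W} and Step 2 we have \eqref{bounded}, and we may assume \eqref{polar} and \eqref{limits}. The sets $G_j:=\{|E_j|\le\eps_j^{-1/4}\}$ satisfy $|Q_L\setminus G_j|\to0$. Uniformly on $G_j$,
\[
R_j^T\nabla y_j\,A_j^{-1}=\Id+\eps_j(E_j-S_K+o(1)).
\]
Moreover $\chi_{G_j}(E_j-S_K)\wto E-S_K$ in $L^2$. Frame indifference, Taylor's formula and the convexity of $\QQ$ give
\[
\liminf_{j\to\infty}\eps_j^{-2}\int_{Q_L}W(\nabla y_jA_j^{-1})\,dx\ge\int_{Q_L}\QQ(E-S_K)\,dx .
\]
With $u$ from Proposition \ref{prp-lin} we conclude that $\liminf\mathcal F_j[y_j]\ge\mathcal F[u]$.
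\end{proof}

\section{Proof of the Main Results}\label{sec-proof}

We use oriented charts in which $|g-\Id|\le\delta$ for a small $\delta>0$. Every point lies in such a chart. Let $p(x):=g(x)^{-1/2}$ be the associated frame. In coordinates, $\exp_x(v)=x+v+O(|v|^2)$. Hence, for fixed $L$ and small $h$,
\begin{equation}\label{cubes}
x+Q_{(1-C\delta)hL}\ \subset\ \mathcal C(p(x),h,L)\ \subset\ x+Q_{(1+C\delta)hL}
\end{equation}
for all $x$ in a given compact part of the chart, with $C=C(n)$.

\subsection{Proof of the lower bound in Theorem \ref{thm-main}}

Suppose $\EE_h[y_h]\le Ch^4$ along a sequence $h\to0$. After passing to a subsequence,
\[
h^{-4}W(dy_h)\vol\wsto\alpha,\qquad h\,\HH\res J_{y_h}\wsto\sigma .
\]
Fix $t,L>0$ and a closed coordinate cube $V$ in the interior of $M$. Place points $x$ on a grid of spacing $(1+C\delta)hL$. By \eqref{cubes}, the cubes $\mathcal C(p(x),h,L)$ are disjoint. We apply Proposition \ref{prp-local} with $r=h$ to those contained in $V$. Adding the estimates gives a Riemann sum, and in the limit
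\[
t\alpha(V)+\sigma(V)\ge(1-C\delta)\int_VL^{-n}m(\sqrt t\,K_{p(x)},L)\,d\vol(x).
\]
As $L\to\infty$, the integrand converges uniformly to $t^{1/5}\Phi(\Rm)$. Let $\alpha'$ and $\sigma'$ be the densities of the absolutely continuous parts of $\alpha$ and $\sigma$. By Lebesgue differentiation, and since $\delta$ is arbitrary,
\begin{equation}\label{weighted}
t\alpha'+\sigma'\ge t^{1/5}\Phi(\Rm)\qquad\text{a.e.\ in }M .
\end{equation}
Using rational $t$ and continuity, we may take the exceptional set independent of $t$. Since $M$ is compact, $h^{-4}\EE_h[y_h]\to(\alpha+\sigma)(M)$. The case $t=1$ of \eqref{weighted} proves the lower bound in \eqref{main}.

\subsection{Proof of the upper bound in Theorem \ref{thm-main}}

Divide $M$ into finitely many Borel sets with negligible boundaries, each relatively compact in one of the above charts. Cover each set by those closed cubes of a grid of spacing $(1-C\delta)hL$ which meet it. Let $x_1,\dots,x_N$ be all the centers, with frames $p_i$. By \eqref{cubes}, the cubes $\mathcal C_i:=\mathcal C(p_i,h,L)$ cover almost all of $M$.

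On each $\mathcal C_i$ choose a bounded almost minimizer $y_i$ from Proposition \ref{prp-local} with $t=1$. Set $y:=y_i$ on $\mathcal C_i\setminus\bigcup_{l<i}\mathcal C_l$. Then $y\in SBV(M;\R^n)$ and $J_y\subset\bigcup_i(J_{y_i}\cup\partial\mathcal C_i)$. Therefore
\[
\EE_h[y]\le h^{n+4}\sum_{i=1}^N\big(m(K_{p_i},L)+CL^{n-1}+o(1)\big),
\]
with $o(1)$ uniform in $i$. By \eqref{rate} and the convergence of Riemann sums,
\[
\limsup_{h\to0}h^{-4}\inf\EE_h\le(1+C\delta)\int_M\Big(\Phi(\Rm)+\frac CL\Big)\,d\vol .
\]
Letting $L\to\infty$ and $\delta\to0$ completes the proof of \eqref{main}.

\subsection{The crack density and proof of Corollary \ref{cor-cuts}}

Let $y_h$ be almost minimizers, and let $\alpha,\sigma$ be subsequential limits as above. By \eqref{main}, the total mass of $\alpha+\sigma$ is $I:=\int_M\Phi(\Rm)\,d\vol$. Together with \eqref{weighted} for $t=1$, this shows that both measures are absolutely continuous and that $\alpha'+\sigma'=\Phi(\Rm)$.

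At almost every point, the nonnegative function $t\mapsto t\alpha'+\sigma'-t^{1/5}\Phi(\Rm)$ thus vanishes at $t=1$. So does its derivative. This gives $\alpha'=\frac15\Phi(\Rm)$ and $\sigma'=\frac45\Phi(\Rm)$. The limits do not depend on the subsequence, which proves \eqref{density} and Theorem \ref{thm-main}.

For the corollary, note that $I>0$ and put $h:=4I/(5\ell)$. If $\HH(J_y)\le\ell$, then \eqref{main} gives
\[
\int_MW(dy)\,d\vol\ge(I-o(1))h^4-h^5\ell=\big(\tfrac15I-o(1)\big)h^4 .
\]
Conversely, fix $\delta>0$ and take almost minimizers for the parameter $(1+\delta)h$. By \eqref{density}, their crack area is less than $\ell$ for large $\ell$. Their elastic energy is $(\frac15I+o(1))(1+\delta)^4h^4$. Since $\frac15Ih^4=4^45^{-5}I^5\ell^{-4}$, the corollary follows. \qed

\subsection{Proof of Theorem \ref{thm-iso}}

\emph{Step 1: A local lower bound.} Let $L:=n^{-1/2}$. By Lemma \ref{lem-cell} and compactness, $m(K_p,L)$ has a positive minimum over all frames. Proposition \ref{prp-local} therefore gives $c_0>0$ and $r_0\in(0,1]$ such that
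\[
\int_BW(d\tilde y)\,d\vol+r^5\HH(J_{\tilde y}\cap B)\ge c_0r^{n+4}
\]
for every geodesic ball $B$ of radius $r\le r_0$ and every $\tilde y\in SBV(B;\R^n)$. After decreasing $r_0$, oriented normal coordinates $\zeta_B$ on $B$ are uniformly bi-Lipschitz and satisfy $W(d\zeta_B)\le C_0r^4$.

Let $r:=r_0h$, and let $\GG(B)$ be the part of $\GG_h[A,y]$ located in $B$. Take $\tilde y=y$ on $A\cap B$ and $\tilde y=\zeta_B$ on $B\setminus A$. This gives
\[
\GG(B)+C_0r^4|B\setminus A|\ge c_0r^{n+4}.
\]
If $C_0|B\setminus A|\le\frac12c_0r^n$, then $\GG(B)\ge\frac12c_0r^{n+4}$. Otherwise $|B\setminus A|\gtrsim|B|$, and the Poincar\'e inequality for $\chi_A$ gives $|A\cap B|\lesssim r\,\HH(\partial^*A\cap B)$. In both cases
\[
\GG(B)\gtrsim h^4|A\cap B| .
\]

\emph{Step 2: Covering.} Let $B_1,\dots,B_N$ be the balls of radius $r$ around a maximal $r$-separated subset of $M$. They cover $M$ with bounded overlap. Summing Step 1 gives $\GG_h[A,y]\gtrsim h^4V$. The isoperimetric inequality on $M$ gives $\GG_h[A,y]\gtrsim h^5V^{(n-1)/n}$. This proves the lower bound.

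\emph{Step 3: Construction.} By continuity of the volume, there are $k\ge1$ and a ball $B_k'\subset B_k$ with the same center such that $A:=B_1\cup\dots\cup B_{k-1}\cup B_k'$ has volume $V$. At each point of $A$ let $y$ be given by the normal coordinates of the first ball containing it, and put $y=0$ elsewhere. Translating the images apart makes $y$ injective on $A$.

If $k=1$, then $A$ is a ball of radius $\rho\sim V^{1/n}$ with $\rho\le h$. Its energy is at most $C(\rho^{n+4}+h^5\rho^{n-1})\lesssim h^5V^{(n-1)/n}$. If $k\ge2$, the disjointness of the balls of half radius gives $k\lesssim V/h^n$. The energy is then at most $Ckh^{n+4}\lesssim h^4V$. \qed

\appendix

\section{Some Auxiliary Facts on Functions with Jumps}\label{app}

We list the published results used above and prove two slicing lemmas. Throughout, $U$ is an open ball or cube.

\begin{enumerate}
\item[(F1)] \emph{Poincar\'e inequality in $SBV$} (\cite{DCL}; see \cite[Theorem 4.14 and Remark 4.15]{AFP}, combined with Chebyshev's inequality). For $\theta\in(0,1)$ there are $\eta,C>0$ as follows. If $v\in SBV(B_r;\R^N)$ and $\HH(J_v)\le\eta r^{n-1}$, then for some constant $c$ we have $|v-c|\le Cr^{1-n}\int_{B_r}|\nabla v|$ outside a set of measure at most $\theta|B_r|$.

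\item[(F2)] \emph{Compactness and semicontinuity} \cite[Theorems 4.7, 4.8 and 5.29]{AFP}. Let $v_j\in SBV(U;\R^N)$, with $\|v_j\|_\infty+\|\nabla v_j\|_{L^2}+\HH(J_{v_j})$ bounded. Then a subsequence converges in $L^1$ to some $v\in SBV$, with $\nabla v_j\wto\nabla v$ in $L^2$. Along it, the jump area in each open set is lower semicontinuous. So is $\int f(\nabla v_j)$, if $f\ge0$ is quasiconvex and $|F|^2/C-C\le f(F)\le C(1+|F|^2)$.

\item[(F3)] \emph{Rigidity.} The quasiconvex envelope of $\dist^2(\cdot,\SO(n))$ is at least $c\dist^2(\cdot,\SO(n))$. This is the estimate of \cite[Theorem 3.1]{FJM} for maps with affine boundary values. If $y\in SBV(U;\R^n)$, $\HH(J_y)<\infty$ and $\nabla y\in\SO(n)$ a.e., then $y$ is a rigid motion on each set of a Caccioppoli partition \cite[Theorem 1.1]{CGP}.

\item[(F4)] \emph{Slicing in $GSBD$} \cite[Section 4, Theorems 8.1 and 9.1]{DM}. A measurable $u$ belongs to $GSBD(U)$ if there is a finite measure $\nu$ such that, for every unit vector $\xi$, almost all slices $s_z:=(\xi\cdot u)_z$ lie in $SBV_{\rm loc}$ and
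\[
\int_{\xi^\perp}\Big(\int_{V_z}|s_z'|\,dt+\#(J_{s_z}\cap V_z)\Big)dz\le\nu(V)
\]
for Borel sets $V$. For $u\in GSBD$ one has $s_z'=(e(u)\xi\cdot\xi)_z$ and
\[
\int_{\xi^\perp}\#(J_{s_z}\cap V_z)\,dz=\int_{J_u\cap V\cap\{[u]\cdot\xi\ne0\}}|\nu_u\cdot\xi|\,d\HH ,
\]
where $[u]$ is the jump and $\nu_u$ the normal.

\item[(F5)] \emph{Removal of small jump sets} \cite{CCS}. For $u\in GSBD^2(U)$ there is $v\in H^1(U;\R^n)$ with $|\{u\ne v\}|\le C\HH(J_u)^{n/(n-1)}$ and $\|e(v)\|_{L^2}\le C\|e(u)\|_{L^2}$, where $C=C(U)$.

\item[(F6)] \emph{Density} \cite[Theorem 1.1]{CC}. For $u\in GSBD^2(U)$ there are bounded $u_k\in SBV(U;\R^n)$, each with bounded approximate gradient, such that $e(u_k)\to e(u)$ in $L^2$ and $\HH(J_{u_k})\to\HH(J_u)$.
\end{enumerate}

\begin{lemma}[One-dimensional alternative]\label{lem-1d}
Let $I$ be a bounded open interval, $w:I\to[-\infty,\infty]$ measurable and $e\in L^2(I)$. Let $\nu$ be a finite measure whose atoms are smaller than one. Suppose that
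\[
|D\beta(w)-\beta'(w)e\,dt|\le\nu\qquad\text{for all }\beta\in\BB .
\]
Then either $w$ is infinite a.e., or $w\in H^1(I)$ and $w'=e$.
\end{lemma}

\begin{proof}
Since $\arctan w\in BV$, a representative of $w$ has one-sided limits in $[-\infty,\infty]$. Suppose they differ at $t$. Take a rational $q$ strictly between them and let $k\to\infty$ in the definition of $\BB$. The jump of $\beta(w)$ at $t$ tends to one in absolute value, which contradicts $\nu(\{t\})<1$. So we may assume that $w$ is continuous with values in $[-\infty,\infty]$.

On the open set $\{|w|<\infty\}$ we have $w\in BV_{\rm loc}$, and the chain rule gives $\beta'(w)|Dw-e\,dt|\le\nu$. The family $\BB$ is countable and $\sup_{\beta\in\BB}\beta'(s)=\infty$ for every real $s$. Hence $Dw=e\,dt$ on this set. In particular $w$ is bounded on each of its components. By continuity, such a component has no endpoint in $I$. The set is therefore empty or equal to $I$.
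\end{proof}

\begin{lemma}[A criterion for $GSBD$]\label{lem-gsbd}
Let $u:U\to\R^n$ be measurable, let $E\in L^2$ be a symmetric matrix field and let $\mu$ be a finite measure on $U$. Suppose the following for a dense set of unit vectors $\xi$. Almost every slice $s_z=(\xi\cdot u)_z$ is piecewise $H^1$ with derivative $(E\xi\cdot\xi)_z$, and
\[
\int_{\xi^\perp}\#(J_{s_z}\cap V_z)\,dz\le\mu(V)\qquad\text{for open }V\subset U .
\]
Then $u\in GSBD^2(U)$, $e(u)=E$ and $\HH\res J_u\le\mu$.
\end{lemma}

\begin{proof}
We first extend the hypothesis to an arbitrary $\xi$. Choose rotations $O_k\to\Id$ such that $\xi_k:=O_k\xi$ lies in the dense set. The functions $\xi_k\cdot u(O_kx)$ converge to $\xi\cdot u$ locally in measure. Their approximate derivatives in direction $\xi$ are $E(O_kx)\xi_k\cdot\xi_k$, which converge in $L^2_{\rm loc}$. Along a subsequence, both convergences hold on a.e.\ line parallel to $\xi$.

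On an interval, consider a sequence with boundedly many jumps which converges in measure and whose derivatives converge in $L^2$. Its limit is piecewise $H^1$ with the limiting derivative, and the number of jumps is lower semicontinuous. Fatou's lemma thus gives the required bound for $V\Subset V'\subset U$, with $\mu(V')$ on the right. By exhaustion we obtain it for all open sets, and by outer regularity for all Borel sets.

Now (F4) with $\nu=|E|\,dx+\mu$ shows that $u\in GSBD$, that $e(u)=E$, and that
\[
\chi_{\{[u]\cdot\xi\ne0\}}\,|\nu_u\cdot\xi|\ \HH\res J_u\le\mu\qquad\text{for every unit vector }\xi .
\]
At each point of $J_u$, the supremum of this density over a countable dense set of directions equals one.
\end{proof}

\end{document}
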